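\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\H{\mathbb H}
\def\P{\mathbb P}
\def\X{\mathcal X}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\g{\mathfrak g}
\def\eps{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Unipotent frame flows and arbitrary invariant measures]{Ergodicity of unipotent frame flows for arbitrary invariant measures, and the dimension of limit sets in rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the frame flow of a rank one locally symmetric manifold, and an ergodic invariant probability measure whose stable conditionals do not lie in a proper subgroup of the horospherical group $N$. Let $U<N$ be a connected subgroup containing $[N,N]$. We prove that if the entropy exceeds the codimension of $U$, then $U$ and $N$ have the same invariant sets, and that otherwise a set of full measure meets each $U$-orbit at most once. No rotation invariance, product structure or finiteness property of the manifold is assumed. This carries the ergodicity theorems of Mohammadi--Oh and Maucourant--Schapira over to all such measures and to all rank one spaces. We deduce a formula for the Hausdorff dimension, in the spherical metric, of the conical limit set of every torsion-free Zariski-dense discrete group in rank one.
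\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem and State of the art}

Let $\H$ be a real, complex, quaternionic or octonionic hyperbolic space, of real dimension at least $3$ and maximal sectional curvature $-1$. Let $G$ be the identity component of its isometry group, and $\Gamma<G$ a torsion-free discrete subgroup with critical exponent $\delta$. The frame flow is the right action of a one-parameter group $A=\{a_t\}$ on $X=\Gamma\backslash G$. Its strong stable leaves are the orbits of a maximal unipotent subgroup $N$.

Put $Z=[N,N]$ and $p=\dim N/Z$. We call a closed connected subgroup $U<N$ \emph{admissible} if it contains $Z$, and we write $\codim U=\dim N/U$. In the real case $Z$ is trivial, so every connected unipotent subgroup is conjugate to an admissible one. In the complex case $Z$ is a one-parameter group, the centre of the Heisenberg group. We ask when $U$ is ergodic for the measures produced by the frame flow.

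\subsubsection{The full horospherical group}
For $U=N$ the answer is known. For an $A$-invariant probability measure, the $N$-invariant sets are those of the Pinsker $\sigma$-algebra \cite{LY}. If $\Gamma$ is Zariski-dense and the Bowen--Margulis--Sullivan measure is finite, the Burger--Roblin measure is $N$-ergodic, by work of Roblin \cite{Ro} and Winter \cite{Wi}.

\subsubsection{Proper subgroups}
Mohammadi and Oh \cite{MO} found that the Burger--Roblin measure of a convex-cocompact real hyperbolic $3$-manifold is ergodic for a one-parameter unipotent flow when $\delta>1$. Maucourant and Schapira \cite{MS} treated real hyperbolic manifolds of any dimension with finite Bowen--Margulis--Sullivan measure. They showed that both measures are $U$-ergodic when $\delta>\codim U$. Dufloux computed the dimension of the Bowen--Margulis--Sullivan measure along $U$ \cite{Du2}, and studied recurrence when $\delta=\codim U$ \cite{Du3}.

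These proofs average $U$ over the compact centraliser $M$ of $A$ and apply a projection theorem valid for almost every direction. They therefore need an $M$-invariant measure. They also give nothing for $U=Z$ in the complex case, since $M$ does not move $Z$. The lack of a suitable projection theorem there is pointed out in \cite{Du2}.

\subsubsection{Limit sets}
The conical limit set $\Lambda_c$ has Hausdorff dimension $\delta$ for the Carnot--Carath\'eodory metric of $\partial\H$ \cite{BJ,Pa}. Outside the real case, this metric is not comparable to the spherical one, and general comparison theorems \cite{BTW} only confine the spherical dimension to an interval. In the complex case, Dufloux \cite{Du1} bounded it from below in terms of the dimension of the Bowen--Margulis--Sullivan measure along $Z$. He computed it for a class of Schottky groups.

\subsubsection{Projections in a prescribed direction}
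Projection theorems for individual directions are known for measures with some independence, such as self-similar, self-affine and stationary measures \cite{HS,Ho,BHR,LPX}. Jordan and Rapaport \cite{JR} handle all ergodic measures on exponentially separated self-similar sets of the line. For a general ergodic CP-distribution in the plane, Wu \cite{Wu} shows that at most countably many directions are exceptional.

\subsection{Results}

Let $\mu$ be an $A$-invariant ergodic probability measure on $X$, of entropy $h$. We call $\mu$ \emph{non-degenerate} if its conditional measures along $N$ are not carried by a proper closed connected subgroup of $N$. This holds for the Bowen--Margulis--Sullivan measure of a Zariski-dense group. It also holds for every $\mu$ with $h>Q-1$, where $Q=p+2\dim Z$.

Let $\lambda$ be the law of $xz$, where $x$ has law $\mu$ and $z\in N$ is independent of $x$, with a law equivalent to Haar measure. When $\mu$ is the Bowen--Margulis--Sullivan measure, $\lambda$ is equivalent to the Burger--Roblin measure. As in \cite{MS}, a measure is called $U$-ergodic if every $U$-invariant Borel set is null or conull.

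\subsubsection{Ergodic properties}

\begin{theo}\label{main}
Let $\mu$ be non-degenerate and $U$ admissible.
\begin{enumerate}
\item If $h>\codim U$, then for each of the measures $\mu$ and $\lambda$, every $U$-invariant Borel set coincides almost everywhere with an $N$-invariant one. Each of them is $U$-ergodic if and only if $(X,\mu,A)$ has the $K$-property.
\item If $h\le\codim U$, there is a set of full $\mu$-measure which meets every $U$-orbit in at most one point.
\end{enumerate}
\end{theo}

\begin{coro}\label{BR}
Let $\Gamma$ be Zariski-dense with finite Bowen--Margulis--Sullivan measure, and let $U$ be admissible. This measure is $U$-ergodic if and only if $\delta>\codim U$. In that case the Burger--Roblin measure is $U$-ergodic too.
\end{coro}

The real case of the corollary is in \cite{MS,Du2}. In complex hyperbolic $n$-space, it shows that the central unipotent flow is ergodic for the Burger--Roblin measure once $\delta>2n-2$.

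\subsubsection{Dimensions}

Let $h_U$ be the dimension of the conditional measures of $\mu$ along $U$ for the Carnot--Carath\'eodory metric, that is, the entropy contribution of $U$. The main step towards Theorem \ref{main} is the following formula, together with a conditional version of it.

\begin{theo}\label{formula}
If $\mu$ is non-degenerate, then $h_U=\max(0,h-\codim U)$ for every admissible $U$.
\end{theo}

The hypothesis cannot be removed, since a degenerate measure satisfies $h_U=h$ for some admissible $U$ of codimension one. The case $U=Z$ settles the dimension problem of \cite{Du1}.

\begin{theo}\label{limit}
If $\Gamma$ is Zariski-dense, the Hausdorff dimension of $\Lambda_c$ for the spherical metric is
\[
\min\Big(\delta,\ \frac{\delta+p}{2}\Big).
\]
\end{theo}

For a geometrically finite group, this is also the dimension of the whole limit set. We do not treat subgroups of $N$ which fail to contain $Z$. We make no claim about $\lambda$ when $h\le\codim U$, and we do not classify $U$-invariant measures.

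\subsection{Overview of the proofs}

\subsubsection{The entropy formula}
Cut a stable plaque into small pieces, and group the pieces into thin strips parallel to $U$. The flow enlarges each piece to unit size, and it is then described by a frame. The proof rests on three facts.
\begin{itemize}
\item If $h_U>0$, a strip contains exponentially many pieces. Since $\Gamma$ is discrete, their frames are exponentially separated.
\item In a fixed chart of $\partial\H$, all these pieces carry nearly the same measure.
\item All these pieces have nearly the same projection to $N/U$.
\end{itemize}
Here ``nearly'' means that a certain mutual information is sublinear. By the chain rule, it is then close to zero at most individual scales. Two close frames define projections which differ locally by a small translation, so the projected measure is almost invariant under that translation. This produces a subgroup $U'$ with one more dimension and $h_{U'}=h_U+1$, and we iterate.

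The translation is Ratner's polynomial shear \cite{Ra}. The idea that a family of projections with positive entropy forces entropy growth comes from \cite{Ho,BHR}, where it is based on independence and an inverse theorem. We use neither of these. Averaging entropy over scales goes back to \cite{Fu,HS}.

\subsubsection{Ergodicity}
A $U$-invariant set generates a factor of the flow, and conditioning on this factor does not change $h_U$. We show that the conditioned measure is still non-degenerate. The formula then says that conditioning does not change $h$ either, so the factor has zero entropy. A short convolution argument passes from $\mu$ to $\lambda$.

\subsection{Organization of the paper}
Section \ref{setup} fixes notation and recalls standard facts. Section \ref{dimension} contains covering estimates. The three facts above are proved in Section \ref{pieces}, and Theorem \ref{formula} in Section \ref{proofformula}. Section \ref{ergodicity} deals with Theorem \ref{main} and Corollary \ref{BR}, and Section \ref{limitsets} with Theorem \ref{limit}.

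\section{Setup and Notations}\label{setup}

\subsection{Lie groups, action on the boundary}

Write $\g=\bigoplus_{i=-2}^2\g_i$, where $\Ad(a_t)=e^{it}$ on $\g_i$. Then $N=\exp(\g_1\oplus\g_2)$ and $Z=\exp\g_2$. Let $N^-$ be the opposite group, $P=MAN$ and $P^-=MAN^-$. We view $N$ as an open subset of $G/P^-=\partial\H$, and write $g\cdot z$ for the action, so that $gz\in(g\cdot z)P^-$. The past and future endpoints of a frame $g$ are $gP^-$ and $gP$.

We use exponential coordinates on $N$, in which left translations are affine. Let $d$ be a left-invariant Carnot--Carath\'eodory distance, and $B_r$ the ball of radius $r$ about $e$. On bounded sets, $d$ lies between multiples of the Euclidean distance and of its square root. On a given bounded set, the maps $z\mapsto g\cdot z$ with $g$ near $e$ are uniformly bi-Lipschitz for $d$. They are also rational of bounded degree, with denominators close to $1$. For a polynomial $f$ on $N$, put $\|f\|=\sup_{B_1}|f|$.

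For $U$ admissible, $V=N/U$ is a Euclidean space. The projection $\pi=\pi_U:N\to V$ satisfies $|\pi z|=d(z,U)$. For $\xi\in\g$, put
\[
\Phi_\xi(z)=\frac{d}{dt}\Big|_{t=0}\pi(\exp(t\xi)\cdot z).
\]
This is the class of $\Ad(z^{-1})\xi$ in $\g/(\mathfrak p^-+\mathfrak u)\simeq V$, so it is a polynomial in $z$ of bounded degree. Let $L$ be the closed subgroup of all $l\in P$ such that $\pi(l\cdot z)=\pi z$ for every $z\in N$.

\begin{lem}\label{shear}
Assume $U\ne N$. For $g,\tilde g$ near $e$ there is $\xi\in\g$, with $\|\Phi_\xi\|\asymp|\xi|\asymp\dist(gL,\tilde gL)$, such that on bounded sets
\[
\pi(\tilde g^{-1}g\cdot z)-\pi z=\Phi_\xi(z)+O(|\xi|^2).
\]
\end{lem}

\begin{proof}
The kernel of $\xi\mapsto\Phi_\xi$ is $\mathfrak k=\{\xi:\Ad(N)\xi\subset\mathfrak p^-+\mathfrak u\}$. It is invariant under $\Ad(N)$ and $\Ad(A)$, hence graded. Suppose it contains a nonzero $\xi\in\g_{-i}$ with $i>0$. If $\theta$ is the Cartan involution, it then contains $[\theta\xi,\xi]$, which is a nonzero element of $\mathfrak a$. This is impossible, because $A$ acts on $V$ by nontrivial homotheties. Thus $\mathfrak k\subset\mathfrak p$, and $\mathfrak k$ is the Lie algebra of $L$. Now write $\tilde g^{-1}g=l\exp\xi$, with $l\in L$ and $\xi$ in a fixed complement of $\mathfrak k$, and use Taylor's formula.
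\end{proof}

\subsection{Measures}

Choose a large $t_0$ such that $a=a_{t_0}$ is ergodic for the given measure; only countably many values are excluded. Put $b=e^{t_0}$ and $\alpha(z)=aza^{-1}$. The map $\alpha$ multiplies distances by $b$. From now on, logarithms and entropies are in base $b$.

We will need to condition on a factor. So let $S$ be a homeomorphism of a compact metric space $\Omega$, and put
\[
\X=X\times\Omega,\qquad T(x,\omega)=(xa^{-1},S\omega).
\]
The group $G$ acts on the first coordinate, and $T(xz)=T(x)\alpha(z)$ for $x\in\X$ and $z\in N$. \emph{Until the end of Section \ref{proofformula}, $\mu$ is any ergodic $T$-invariant probability measure on $\X$, and $h$ is its entropy relative to $\Omega$.} When $\Omega$ is a point, this is the $h$ of the introduction.

For $U$ admissible, let $\sigma_x^U$ be the leafwise measures of $\mu$. They are Radon measures on $U$, defined up to a scalar. We write $\sigma_x=\sigma_x^N$, and we define non-degeneracy as before. The following facts are in \cite[\S\S6--7]{EL1}; see \cite{EL2,EL3} for the version with the parameter space $\Omega$.
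\begin{itemize}
\item[(L1)] On a conull set, $e\in\supp\sigma^U_x$ and $\sigma^U_{Tx}\propto\alpha_*\sigma^U_x$. If $x$ and $xu$ lie in this set, then $\sigma_x^U\propto u_*\sigma^U_{xu}$.
\item[(L2)] In a flow box for $N$, the conditional measures on plaques are normalised restrictions of translates of the $\sigma_x$. Conditioning further on cosets of $U$ gives the $\sigma^U_x$.
\item[(L3)] Almost surely, $\log\sigma_x^U(B_r)/\log r$ tends to a constant $h_U$ as $r\to0$. One has $h_N=h\le Q$. Moreover $h_U=0$ if and only if $\sigma^U_x$ is almost surely a Dirac mass.
\item[(L4)] When $\Omega$ is a point, every set of the Pinsker $\sigma$-algebra coincides almost everywhere with an $N$-invariant Borel set.
\end{itemize}
Fact (L4) is the Rokhlin--Sinai theorem \cite{Rk}, applied to the generating $\sigma$-algebra subordinate to $N$ built in \cite{EL1}. Compare \cite[Theorem B]{LY}.

A proper connected subgroup of $N$ has a proper image in $N/Z$. The span of the image of $\supp\sigma_x$ in $N/Z$ is $T$-invariant, hence constant. So $\mu$ is degenerate exactly when the $\sigma_x$ are carried by a fixed admissible subgroup of codimension one.

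\subsection{Partitions and entropy}

The spaces $N$, $V$ and a chart of $G/L$ are doubling metric spaces. They carry nested partitions such that cells of generation $k$ have diameter $O(b^{-k})$, and a ball of radius $b^{-k}$ meets $O(1)$ of them \cite{KRS}. We write $[\,\cdot\,]_k$ for the cell of generation $k$ containing a point. After intersecting partitions, we may assume that $[z]_k$ determines $[\pi z]_k$.

To the cell $[z]_k$ we attach a point $z_k$ at distance $O(b^{-k})$ from it, in such a way that $\pi z_k$ depends only on $[\pi z]_k$. The rescaled position
\[
z^{(k)}=\alpha^k(z_k^{-1}z)
\]
stays in a fixed bounded set.

Fix a flow box $\Sigma B_r$ of positive measure, where $\Sigma=x_0\Theta^-\times\Omega$ and $\Theta^-$ is a neighbourhood of $e$ in $P^-$. We take $r$ and $\Theta^-$ much smaller than the injectivity radius at $x_0$. A random point $x=yz$, with $y\in\Sigma$ and $z\in B_r$, is called \emph{$C$-regular} if its law is at most $C\mu$. Then $T^kx=T^k(yz_k)z^{(k)}$, and the law of $T^kx$ is also at most $C\mu$.

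We write $H$ for Shannon entropy and $I$ for mutual information, and we use three standard facts.
\begin{itemize}
\item[(E1)] Suppose that, given $\F$, the variable $Y$ takes at most $b^{k_2}$ values, and lies with probability $1-\eps$ in an $\F$-measurable set of at most $b^{k_1}$ values. Then $H(Y|\F)\le k_1+\eps k_2+1$.
\item[(E2)] By the chain rule, applied to each residue class modulo $m$,
\[
\textstyle\sum_{j\ge0} I([\kappa]_{j+m};Y\mid\F,[\kappa]_j)\le m\,I(\kappa;Y|\F).
\]
\item[(E3)] (Pinsker's inequality.) The mean total variation distance between the law of $Y$ given $(\F,Y')$ and its law given $\F$ is $O(I(Y;Y'|\F)^{1/2})$.
\end{itemize}

\section{Dimension properties of the conditional measures}\label{dimension}

\subsection{Algebraic sets}

\begin{lem}\label{zariski}
If $\mu$ is non-degenerate, then almost every $\sigma_x$ gives zero mass to the zero set of every nonzero polynomial.
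\end{lem}

\begin{proof}
Suppose this fails with positive probability for polynomials of degree at most $D$. Let $\Delta(x)$ be the infimum of $\sigma_x(B_1)^{-1}\int_{B_1}|f|\,d\sigma_x$ over such polynomials with $\|f\|=1$. For a Radon measure $\sigma$ on $N$ and a compact set $Y$, Fubini's theorem and the doubling property of $N$ give
\[
\int_Y\frac{\sigma(zB_\rho\setminus Y)}{\sigma(zB_\rho)}\,d\sigma(z)\le C\sigma(YB_\rho\setminus Y)\longrightarrow0\qquad(\rho\to0).
\]
Apply this on plaques, with $Y$ contained in a zero set. We find that $\Delta(T^k(yz))\to0$ in measure on $Y$. Since $\mu$ is invariant, $\Delta$ vanishes on a set of positive measure.

Almost every backward orbit visits this set infinitely often. Hence the space $\mathcal I_x$ of polynomials of degree at most $D$ vanishing on $\supp\sigma_x$ is almost surely nonzero. We have $\mathcal I_{Tx}=\mathcal I_x\circ\alpha^{-1}$. The map $\alpha$ acts diagonalisably on polynomials, with positive eigenvalues, so its orbits in a Grassmannian converge to fixed points. By Poincar\'e recurrence and ergodicity, $\mathcal I_x$ is a constant space $\mathcal I$.

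By (L1), left translations by elements of $\supp\sigma_x$ preserve $\mathcal I$. The stabiliser of $\mathcal I$ in $N$ is algebraic, hence connected. It is a proper subgroup, since $\mathcal I\neq0$ and all elements of $\mathcal I$ vanish at $e$. So $\mu$ is degenerate.
\end{proof}

\begin{lem}\label{nonconc}
Let $\mu$ be non-degenerate. For all $C,D,\eps$ there is $c>0$ such that the following holds for large $k$. Let $x=yz$ be $C$-regular. Let $f$ be a random polynomial of degree at most $D$, conditionally independent of $z$ given $(y,[z]_k)$. Then
\[
\P\big(|f(z^{(k)})|<c\|f\|\big)\le\eps .
\]
\end{lem}

\begin{proof}
Integrating over the extra randomness, we may assume that $f$ is a function of $(y,[z]_k)$. It is then enough to bound the $\mu$-measure of the event.

Fix $R$ such that cells of generation $k$ have diameter less than $Rb^{-k}$, and fix $\eps'>0$. Let $\X(c)$ be the set of $x$ such that
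\[
\sigma_x\big(B_R\cap\{|f|<c\|f\|\}\big)\le\eps'\sigma_x(B_R)
\]
for all $f$ of degree at most $D$. By Lemma \ref{zariski} and compactness of the unit sphere of polynomials, $\mu(\X(c))\to1$ as $c\to0$.

Suppose that a cell contains a point $z$ with $T^k(yz)\in\X(c)$. Translation by a bounded element changes $\|f\|$ by a bounded factor. So, after dividing $c$ by a constant, the bad part of this cell has at most $\eps'$ times the conditional measure of $zB_{Rb^{-k}}$. These balls have bounded overlap. Summing over cells and integrating over $y$, we get the bound $\mu(\X\setminus\X(c))+O(\eps')$.
\end{proof}

\subsection{Strips}

Admissible subgroups of a given dimension form a Grassmannian.

\begin{lem}\label{strips}
Let $\mathcal U$ be a compact family of admissible subgroups, with $h_U<s$ for each $U\in\mathcal U$. There are $s'<s$ and sets $\X_m$ with the following properties.
\begin{enumerate}
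\item $\mu(\X_m)\to1$, and almost every $x$ satisfies $T^mx\in\X_m$ for all large $m$.
\item For all $R>0$, $x\in\X$ and $U\in\mathcal U$, the set
\[
\{z\in B_R:\ d(z,U)\le Rb^{-m},\ xz\in\X_m\}
\]
is covered by $O_R(b^{s'm})$ balls of radius $b^{-m}$.
\end{enumerate}
\end{lem}

\begin{proof}
By compactness, it suffices to treat a neighbourhood of one subgroup $U$; one then intersects finitely many sets $\X_m$. Choose $\eps$ with $s':=h_U+(2Q+2)\eps<s$.

By (L3), for large $\ell$ there is a compact set $\mathcal C$ of measure greater than $1-\eps$, on which (L1) holds and
\[
\sigma^U_x(B_{b^{-\ell}})\ge b^{-(h_U+\eps)\ell}\sigma^U_x(B_4).
\]
For any $x\in\X$, the set $\{u\in U\cap\overline{B_1}:xu\in\mathcal C\}$ contains at most $b^{(h_U+\eps)\ell}$ points at mutual distance at least $3b^{-\ell}$. Indeed, the balls $uB_{b^{-\ell}}$ about such points are disjoint and lie in $B_2\subset uB_4$.

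By compactness, there are an open set $O\supset\mathcal C$ and $\tau>0$ such that the same bound holds for the set
\[
\{z\in\overline{B_1}:\ d(z,U')\le\tau,\ xz\in O\},
\]
for all $x\in\X$ and all $U'$ near $U$.

Call a time $k\in[0,m)$ bad for $x$ if $T^kx\notin O$. Let $\X_m$ be the set of points with at most $2\eps m$ bad times. Property (1) follows from Birkhoff's theorem.

Now consider the set in (2), for a subgroup $U'$ near $U$. For each of its points $z$, choose a residue class modulo $\ell$ containing at most $2\eps m/\ell$ bad times of $xz$. Record this class and these times. There are at most $\ell\,2^{m/\ell+1}$ possible records, and we count the points with a given record.

Let $k$ be a time of the class, and consider those points which lie in a ball of radius $b^{-k}$ centred at one of them, say $z_0$. After translation by $z_0^{-1}$ and dilation by $\alpha^k$, they lie within $2Rb^{k-m}$ of $U'$. This is at most $\tau$, except for boundedly many $k$. So they are covered by $C_0b^{(h_U+\eps)\ell}$ balls of radius $b^{-k-\ell}$ if $k$ is good, and by $C_0b^{Q\ell}$ such balls in any case. Here $C_0$ depends only on $N$. Multiplying over $k$, we need
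\[
O_{R,\ell}\big((2C_0)^{m/\ell}\,b^{(h_U+\eps+2\eps Q)m}\big)
\]
balls in all. This is $O(b^{s'm})$ if $\ell$ was chosen large enough.
\end{proof}

We will use the lemma in the following form. Suppose we know $y$, the cell $[z]_l$, a subgroup $U\in\mathcal U$, and $\pi_Uz$ up to an error $O(b^{-l-m})$. Then
\begin{equation}\label{count}
T^lx\in\X_m\quad\Longrightarrow\quad[z]_{l+m}\text{ has }O(b^{s'm})\text{ possible values.}
\end{equation}

\begin{lem}\label{entropies}
Let $U$ be admissible. Uniformly over $C$-regular points, as $k\to\infty$,
\begin{enumerate}
\item $H([z]_k\mid y)=hk+o(k)$;
\item $H([z]_{l+k}\mid y,[z]_l,[\pi z]_{l+k})\le h_Uk+o(k)$, uniformly in $l\ge0$;
\item $H([\pi z]_k\mid y)=(h-h_U)k+o(k)$.
\end{enumerate}
In particular $h_U\le h\le h_U+\codim U$.
\end{lem}

\begin{proof}
By (L2) and (L3), with probability tending to $1$, the ball of radius $b^{-k}$ about $z$ has $\mu$-conditional measure $b^{-hk+o(k)}$ given $y$. So the typical points of a plaque lie in $b^{hk+o(k)}$ cells, each of measure at most $b^{-hk+o(k)}$. Outside an event of probability $\eps$, the conditional law of $z$ has density at most $C/\eps$ with respect to that of $\mu$. This gives (1). The same argument on cosets of $U$ gives $H([z]_k\mid y,\pi z)=h_Uk+o(k)$.

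Assertion (2) follows from \eqref{count} and (E1). Taking $l=0$, we get
\[
h_Uk-o(k)\le H([z]_k\mid y,\pi z)\le H([z]_k\mid y,[\pi z]_k)\le h_Uk+o(k).
\]
Subtracting this from (1) gives (3).
\end{proof}

\subsection{Past endpoints}

\begin{lem}\label{endpoints}
Let $x_1\in X$, $\eps>0$, and let $\mathcal K_1\subset N$ and $\mathcal K_2\subset P^-$ be compact. There are sets $\mathcal Y_k$ with $\mu(\mathcal Y_k)\to1$ such that, for every $\omega$, the set
\[
\{\zeta\in\mathcal K_1:\ (x_1\zeta q,\omega)\in\mathcal Y_k\text{ for some }q\in\mathcal K_2\}
\]
is covered by $O(b^{(h+\eps)k})$ balls of radius $b^{-k}$.
\end{lem}

\begin{proof}
Let $\eps'$ be small, and choose a compact set $\mathcal K\subset X$ with $\mu(\mathcal K\times\Omega)>1-\eps'$. Let $\rho$ be much smaller than the injectivity radius on $\mathcal K$. Partition $X$ into $X\setminus\mathcal K$ and finitely many very small subsets of $\mathcal K$.

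By the relative Shannon--McMillan--Breiman theorem and Birkhoff's theorem, there are sets $\mathcal Y_k$ of measure tending to $1$ with two properties. For each $\omega$, their points have at most $b^{(h+\eps')k}$ itineraries of length $k$. Each of these itineraries leaves $\mathcal K$ at most $2\eps'k$ times.

Fix $\omega$ and an itinerary. Split the corresponding pairs $(\zeta,q)$ into $O(1)$ classes of diameter at most $\rho$ in each variable. Suppose that at time $i$ a class has $\zeta$-diameter at most $\rho b^{-i}$. The images under $T^i$ of two of its points differ by
\[
g_i=q_i^{-1}\alpha^i(\zeta^{-1}\zeta')\,q_i',\qquad\text{where } q_i=a^iqa^{-i},\ q_i'=a^iq'a^{-i}.
\]
The elements $q_i$ stay bounded, and $g_i$ is within $O(\rho)$ of $e$.

If the itinerary is in $\mathcal K$ at time $i$, the two images lie in one very small set, so $g_i$ is very close to $e$. Now $\alpha^i(\zeta^{-1}\zeta')=(q_ig_iq_i^{-1})\cdot e$. So for a fine enough partition, $d(\zeta,\zeta')\le\rho b^{-i-1}$. If the itinerary is outside $\mathcal K$, we split the class into $C_1$ classes of $\zeta$-diameter at most $\rho b^{-i-1}$, where $C_1$ depends only on $N$ and $b$.

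After $k$ steps there are $O(C_1^{2\eps'k})$ classes for each itinerary. Taking $\eps'$ small finishes the proof.
\end{proof}

\section{Plenty of pieces in the same strip}\label{pieces}

In this section $U\ne N$ is admissible, and $\mu$ may be degenerate.

\subsection{The frame of a piece}

There is a compact set which contains $T^n(yz_n)$ for at least half of the $\mu$-mass of the box, for every $n$. Cover it by finitely many sets $x_1\Theta\times\Omega$, where $\Theta$ is a neighbourhood of $e$ in $G$, as small as we need. For one point $x_1$, some $C$, and infinitely many $n$, the set
\[
\{yz\in\Sigma B_r:\ T^n(yz_n)\in x_1\Theta\times\Omega\}
\]
has measure at least $1/C$. We let $n$ tend to infinity along these values, and we choose $x=yz$ at random in this set according to $\mu$. This point is $C$-regular.

Write the $X$-coordinate of $T^n(yz_n)$ as $x_1g$ with $g\in\Theta$, and put
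\[
\kappa=gL,\qquad\zeta=g\cdot z^{(n)},\qquad\Xi=\pi z^{(n)}=b^n(\pi z-\pi z_n).
\]
The frame $g$ is a function of $y$ and of the \emph{piece} $[z]_n$. The point $\zeta$ is the past endpoint of $T^nx$ in the chart at $x_1$. The variable $\Xi$ is the transverse position of $z$ in its \emph{strip} $[\pi z]_n$.

The map $\zeta\mapsto\pi(g^{-1}\cdot\zeta)$ depends only on $\kappa$, and we denote it by $F_\kappa$. It is smooth in $(\kappa,\zeta)$, and
\[
\Xi=F_\kappa(\zeta).
\]

\subsection{Separation}

\begin{lem}\label{separation}
Given $y$, only $O(1)$ pieces have their $\kappa$ in a given ball of radius $b^{-2n}$.
\end{lem}

\begin{proof}
It is enough to treat a ball of radius $cb^{-2n}$, with $c$ a small constant. Consider two pieces in this ball, with base points $z_n,\tilde z_n$ and frames $g,\tilde g$. Since $L\subset P$, we can write $g^{-1}\tilde g=n^-lw$. Here $n^-\in N^-$ is within $O(cb^{-2n})$ of $e$ for a Riemannian metric, and $l\in MA$ and $w\in N$ are small. Applying $T^{-n}$, we get
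\[
y\tilde z_n=yz_n\,(a^{-n}n^-a^n)\,l\,\alpha^{-n}(w).
\]
The element acting on $yz_n$ is small, and so is $z_n^{-1}\tilde z_n$. Both lie within the injectivity radius, so they are equal. The decomposition in $N^-MAN$ is unique, hence $z_n^{-1}\tilde z_n=\alpha^{-n}(w)$. Therefore $d(z_n,\tilde z_n)=O(b^{-n})$.
\end{proof}

\subsection{Approximate independence}

Let $\F$ be the $\sigma$-algebra generated by $y$ and the strip $[\pi z]_n$.

\begin{lem}\label{indep}
For each fixed integer $\beta\ge1$,
\begin{enumerate}
\item $H([\kappa]_{2n}\mid\F)\ge h_Un-o(n)$;
\item $I([z]_n;[\zeta]_{\beta n}\mid\F)=o(n)$;
\item $I([z]_n;[\pi z]_{n+\beta n}\mid\F)=o(n)$.
\end{enumerate}
\end{lem}

\begin{proof}
Lemma \ref{entropies} gives $H([z]_n|\F)=h_Un+o(n)$. With Lemma \ref{separation}, this proves (1).

The $\Omega$-coordinate of $T^nx$ is a function of $y$. So Lemma \ref{endpoints} and (E1) give $H([\zeta]_{\beta n}|\F)\le h\beta n+o(n)$. On the other hand, $g$ is bi-Lipschitz, so
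\[
H([\zeta]_{\beta n}\mid y,[z]_n)=H([z]_{n+\beta n}\mid y,[z]_n)+O(1)=h\beta n+o(n).
\]
This proves (2).

Finally, put $k=n+\beta n$. By Lemma \ref{entropies}, $H([\pi z]_k|\F)=(h-h_U)\beta n+o(n)$. By the same lemma,
\begin{align*}
H([\pi z]_k\mid y,[z]_n)&=H([z]_k\mid y,[z]_n)-H([z]_k\mid y,[z]_n,[\pi z]_k)\\
&\ge(h-h_U)\beta n-o(n).
\end{align*}
This proves (3).
\end{proof}

\section{The entropy formula}\label{proofformula}

\subsection{Gaining one dimension}

\begin{prop}\label{step}
Let $\mu$ be non-degenerate, and let $U\neq N$ be admissible with $h_U>0$. There is an admissible $U'\supset U$, with $\dim U'=\dim U+1$, such that $h_{U'}\ge h_U+1$.
\end{prop}

Let us first deduce the formula. If $h_U>0$, iterating the proposition gives $h\ge h_U+\codim U$. The reverse inequality always holds, by Lemma \ref{entropies}. In particular $h\le\codim U$ when $h_U=0$. So every non-degenerate $\mu$ on $\X$ satisfies
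\begin{equation}\label{relative}
h_U=\max(0,h-\codim U).
\end{equation}
Theorem \ref{formula} is the case where $\Omega$ is a point.

To prove the proposition, we keep the notation of Section \ref{pieces}. For an integer $j\in[\sqrt n,2n]$, let $\F_j$ be generated by $\F$ and $[\kappa]_j$. Let $\tilde x$ be a copy of $x$, conditionally independent of $x$ given $\F_j$. A tilde marks the quantities attached to $\tilde x$. We write $\overline\P$ for probabilities averaged over $j$.

\subsection{Close frames give different projections}

\begin{lem}\label{drift}
There is $c_0>0$ such that, for large $n$,
\[
\overline\P\big(|F_{\tilde\kappa}(\zeta)-F_\kappa(\zeta)|\ge c_0b^{-j}\big)\ge c_0.
\]
\end{lem}

\begin{proof}
Fix an integer $l$. By Lemma \ref{indep}(1) and telescoping, the average over $j$ of $H([\kappa]_{j+l}|\F_j)$ is at least $lh_U/2-o(1)$. By conditional independence and (E1),
\[
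H([\kappa]_{j+l}\mid\F_j)=H([\kappa]_{j+l}\mid\F_j,\tilde\kappa)\le C_2+C_2\,l\,\P\big(\dist(\kappa,\tilde\kappa)\ge b^{-j-l}\big),
\]
where $C_2$ does not depend on $l$. Choose $l>4C_2/h_U$. Then $\overline\P(\dist(\kappa,\tilde\kappa)\ge b^{-j-l})$ is bounded below by a positive constant.

By Lemma \ref{shear},
\[
F_{\tilde\kappa}(\zeta)-F_\kappa(\zeta)=\Phi_\xi(z^{(n)})+O(b^{-2j}),\qquad\|\Phi_\xi\|\asymp\dist(\kappa,\tilde\kappa).
\]
The vector $\xi$ depends only on $g$ and $\tilde g$. It is therefore conditionally independent of $z$ given $(y,[z]_n)$. Apply Lemma \ref{nonconc} to the largest coordinate of $\Phi_\xi$, and recall that $j\ge\sqrt n$.
\end{proof}

\subsection{Approximate invariance under a translation}

Fix a large integer $m$, and let $n$ be large in terms of $m$. Let $\G_j$ be the $\sigma$-algebra generated by $\F$, $[\kappa]_{j+m}$, $[\tilde\kappa]_{j+m}$ and $[\zeta]_m$. Choose points $\kappa_*,\tilde\kappa_*,\zeta_*$ in these three cells, depending only on the cells, and put
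\[
w=b^j\big(F_{\tilde\kappa_*}(\zeta_*)-F_{\kappa_*}(\zeta_*)\big)\in V.
\]
The points $\kappa_*$ and $\tilde\kappa_*$ lie in one cell of generation $j$. So $|w|=O(1)$, and $F_{\tilde\kappa_*}-F_{\kappa_*}$ has Lipschitz constant $O(b^{-j})$. It follows that
\begin{equation}\label{translation}
F_{\kappa_2}(\zeta_2)-F_{\kappa_1}(\zeta_1)=b^{-j}w+O(b^{-j-m})
\end{equation}
whenever $\kappa_1\in[\kappa]_{j+m}$, $\kappa_2\in[\tilde\kappa]_{j+m}$, $\zeta_1\in[\zeta]_m$ and $[\zeta_2]_{3n}=[\zeta_1]_{3n}$.

\begin{lem}\label{invariance}
There are events $E_j\in\G_j$, on which $w\neq0$, with $\overline\P(E_j)\ge c_0/2$ and the following property. Put $U'=\pi^{-1}(\R w)$ on $E_j$, and $U'=U$ elsewhere. Let $\Psi$ be the cell of $\pi_{U'}z$ in a grid of mesh $b^{-n-j}$. Then
\[
H\big([\pi z]_{n+j}\bigm|\G_j,[\pi z]_{n+j-m},\Psi\big)\ge\P(E_j)\,m-O(1),
\]
where the constant does not depend on $m$, $n$ or $j$.
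\end{lem}

\begin{proof}
Let $Y$ be either $[\zeta]_{3n}$ or the pair $([\pi z]_{4n},[\zeta]_m)$. Recall that $\kappa$ is a function of $(y,[z]_n)$ and that $m$ is fixed. So Lemma \ref{indep} gives $I(\kappa;Y|\F)=o(n)$.

By (E2) and (E3), the law of $Y$ given $(\F,[\kappa]_{j+m})$ is $o(1)$-close to its law given $\F_j$, in mean total variation and on average over $j$. The same is true for $\tilde x$. Hence the law of $Y$ given $(\F,[\kappa]_{j+m})$ is $o(1)$-close to that of $\tilde Y$ given $(\F,[\tilde\kappa]_{j+m})$. Since $Y$ determines $[\zeta]_m$, this remains true in mean after conditioning on the value of $[\zeta]_m$.

Let $\nu$ be the law of $x$ given $\G_j$. Let $\tilde\nu$ be the law of $\tilde x$ given $\F$ and $[\tilde\kappa]_{j+m}$, and given that $\tilde\zeta$ lies in the cell $[\zeta]_m$. Define $E_j$ by two conditions:
\begin{itemize}
\item $|w|\ge c_0/2$;
\item $\tilde\nu$ is defined, and the laws of $[\zeta]_{3n}$ under $\nu$ and $\tilde\nu$ are within $b^{-2m}$ in total variation, as are the laws of $[\pi z]_{4n}$.
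\end{itemize}
The second condition has $\overline\P$-probability $1-o(1)$. The first has $\overline\P$-probability at least $c_0$ for large $m$, by Lemma \ref{drift} and \eqref{translation}. So $\overline\P(E_j)\ge c_0/2$.

Now fix the data of $\G_j$, inside $E_j$. Couple $\nu$ with $\tilde\nu$ so that the cells $[\zeta]_{3n}$ agree as often as possible. When they agree, the two values of $\Xi$ differ by $b^{-j}w+O(b^{-j-m})$, by \eqref{translation}. Next couple $\tilde\nu$ with $\nu$ so that the cells $[\pi z]_{4n}$ agree as often as possible. When they agree, the two values of $\Xi$ differ by $O(b^{-3n})$.

Compose these two couplings $\lfloor b^m\rfloor$ times. We obtain variables $\Xi_0,\Xi_1,\dots$, each with the law of $\Xi$ under $\nu$. With probability at least $1-2b^{-m}$,
\begin{equation}\label{chain}
\Xi_t=\Xi_0+t\,b^{-j}w+O(b^{-j})\qquad\text{for all }1\le t\le b^m.
\end{equation}

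Choose $t$ uniformly in this range, independently of everything else. Then $\Xi_t$ still has the law of $\Xi$, so we may use it to compute the entropy in the statement. Condition on $\Xi_0$ and on the event \eqref{chain}. The point $\Xi_t$ is within $O(b^{m-j})$ of $\Xi_0$, and within $O(b^{-j})$ of the line $\Xi_0+\R w$. So $[\pi z]_{n+j-m}$ and $\Psi$ take $O(1)$ values. On the other hand, $[\pi z]_{n+j}$ determines $t$ up to $O(1)$ choices, because $|w|\ge c_0/2$. The conditional entropy on $E_j$ is therefore at least $(1-2b^{-m})(m-O(1))$.
\end{proof}

\subsection{Proof of Proposition \ref{step}}

Suppose that $h_{U'}<h_U+1$ for every admissible $U'\supset U$ with one more dimension. Lemma \ref{strips} applies to this compact family, with an exponent $h_U+1-\eta$ for some $\eta\in(0,1)$. It also applies to $U$ itself, with exponent $h_U+\eps$, where $\eps=\eta c_0/4$. Let $\X_m$ be the intersection of the two resulting sets.

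Put $k=n+j$, and let $\mathcal H$ be generated by $\G_j$ and $[z]_{k-m}$. Given $\G_j$ and $[\pi z]_k$, the variable $\Psi$ takes $O(1)$ values. So Lemma \ref{invariance} gives
\begin{align*}
H([\pi z]_k\mid y,[\pi z]_{k-m})&\ge H([\pi z]_k\mid\G_j,[\pi z]_{k-m})\\
&\ge H(\Psi\mid\G_j,[\pi z]_{k-m})+\P(E_j)m-O(1)\\
&\ge H(\Psi\mid\mathcal H)+\P(E_j)m-O(1)\\
&\ge H([z]_k\mid\mathcal H)-H([z]_k\mid\mathcal H,\Psi)+\P(E_j)m-O(1).
\end{align*}

We estimate the two entropies in the last line. Given $(y,[z]_{k-m})$, the frame $\kappa$ is known, $\tilde\kappa$ is independent of $z$, and $[\zeta]_m$ takes $O(1)$ values because $j\ge2m$. Hence
\[
H([z]_k\mid\mathcal H)\ge H([z]_k\mid y,[z]_{k-m})-O(1).
\]
The subgroup $U'$ is $\mathcal H$-measurable. Applying \eqref{count} with $l=k-m$, and then (E1), we get
\[
H([z]_k\mid\mathcal H,\Psi)\le(h_U+\eps)m+\P(E_j)(1-\eta)m+CQ\,\mu(\X\setminus\X_m)\,m+O(1).
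\]

Now average over $j$ and let $n\to\infty$. By Lemma \ref{entropies} and telescoping, the average of $H([\pi z]_k\mid y,[\pi z]_{k-m})$ tends to $(h-h_U)m$. Likewise, the average of $H([z]_k\mid y,[z]_{k-m})$ tends to $hm$. We obtain
\[
(h-h_U)m\ge(h-h_U)m+\Big(\frac{\eta c_0}{2}-\eps-CQ\,\mu(\X\setminus\X_m)\Big)m-O(1),
\]
where the last constant does not depend on $m$. This is false for large $m$. \qed

\section{Ergodicity}\label{ergodicity}

From now on, $\mu$ is again a non-degenerate $A$-invariant ergodic measure on $X$.

\subsection{Conditioning preserves non-degeneracy}

\begin{prop}\label{extension}
Let $\hat\mu$ be an ergodic $T$-invariant measure on $X\times\Omega$ which projects to $\mu$. If its entropy $\hat h$ relative to $\Omega$ is positive, then $\hat\mu$ is non-degenerate.
\end{prop}

\begin{proof}
Suppose that the leafwise measures of $\hat\mu$ are carried by an admissible subgroup $U$ of codimension one. Apply the construction of Section \ref{pieces} to $\hat\mu$ and $U$. Then $\pi z$ is a function of $y$, so $\F$ is generated by $y$. Let $\beta$ be a large integer, to be chosen. We show that a certain polynomial is very small at $z^{(n)}$, and then that it cannot be.

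\emph{Step 1.} Let $\tilde x$ be a copy of $x$, conditionally independent of $x$ given $(y,[\zeta]_{\beta n})$. By Lemmas \ref{entropies}(1), \ref{indep}(2) and \ref{separation}, and by (E1),
\[
\hat hn-o(n)\le H([z]_n\mid y,[\zeta]_{\beta n},\tilde\kappa)\le O(1)+Qn\,\P\big(\dist(\kappa,\tilde\kappa)\ge b^{-2n}\big).
\]
So for large $n$, we have $\dist(\kappa,\tilde\kappa)\ge b^{-2n}$ with probability at least $c_1=\hat h/(2Q)$.

Since $\pi z=\pi\tilde z$, we have $F_\kappa(\zeta)=F_{\tilde\kappa}(\tilde\zeta)$. Also $d(\zeta,\tilde\zeta)=O(b^{-\beta n})$. Therefore $F_{\tilde\kappa}(\zeta)-F_\kappa(\zeta)=O(b^{-\beta n})$.

Let $f$ be the numerator of the rational function $z'\mapsto\pi(\tilde g^{-1}g\cdot z')-\pi z'$. Its degree is at most a constant $D$. By Lemma \ref{shear}, $\|f\|\asymp\dist(\kappa,\tilde\kappa)$. Thus, with probability at least $c_1$, the polynomial $f$ is nonzero and
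\begin{equation}\label{small}
|f(z^{(n)})|=O(b^{-(\beta-2)n})\,\|f\|.
\end{equation}

\emph{Step 2.} Let $y_0$ be the $X$-coordinate of $y$. The point $y_0z$ is $C$-regular for $\mu$. The polynomial $f$ is a function of $y_0$, $[z]_n$ and $Y=[\tilde z]_n$, and $H(Y)\le Qn+O(1)$.

For $k\ge n$, define $f_k$ by $f_k(z^{(k)})=f(z^{(n)})$. A ball of radius $\rho$ contains a Euclidean ball of radius comparable to $\rho^2$. Hence $\|f_k\|\ge c\,b^{-2D(k-n)}\|f\|$ for some constant $c>0$.

Suppose first that $Y$ is replaced by a copy which is conditionally independent of $z$ given $(y_0,[z]_k)$. By Lemma \ref{nonconc} for $\mu$, there are $c'>0$ and $\ell$ such that, with probability at least $1-c_1/4$,
\[
|f_k|\ge c'\|f_k\|\quad\text{on the whole rescaled cell }[z]_{k+\ell}.
\]
This event depends only on $(y_0,[z]_{k+\ell},Y)$.

By (E2), for any integer $\beta'\ge2$ there is $k\in[n,\beta'n]$ with
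\[
I([z]_{k+\ell};Y\mid y_0,[z]_k)\le 2\ell Q/(\beta'-1).
\]
Choose $\beta'$ so large that, by (E3), the replacement of $Y$ changes the probability of the event by at most $c_1/4$. This choice does not depend on $\beta$. For the true $Y$, we conclude that
\[
|f(z^{(n)})|\ge cc'\,b^{-2D\beta'n}\|f\|
\]
with probability at least $1-c_1/2$. If $\beta>2D\beta'+2$ and $n$ is large, this contradicts \eqref{small}.
\end{proof}

\subsection{Proof of Theorem \ref{main} for $\mu$}

If $h\le\codim U$, then $h_U=0$ by Theorem \ref{formula}. The measures $\sigma^U_x$ are Dirac masses, by (L3). So the conull set of (L1) meets each $U$-orbit at most once. This proves (2).

Assume $h>\codim U$, and let $E$ be a $U$-invariant Borel set. Take $\Omega=\{0,1\}^\Z$ with the shift, and put
\[
\omega(x)=\big(1_E(xa^{-k})\big)_{k\in\Z}.
\]
Let $\hat\mu$ be the image of $\mu$ under $x\mapsto(x,\omega(x))$. Since $a$ normalises $U$, the map $\omega$ is $U$-invariant. So $\hat\mu$ and $\mu$ have the same leafwise measures along $U$.

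In particular $\hat h\ge h_U>0$, and $\hat\mu$ is non-degenerate by Proposition \ref{extension}. Applying \eqref{relative} to both measures, we get
\[
\hat h=h_U+\codim U=h.
\]
By the Abramov--Rokhlin formula, the factor $\omega$ has entropy $h-\hat h=0$. Thus $E$ belongs to the Pinsker $\sigma$-algebra. By (L4), it coincides almost everywhere with an $N$-invariant set.

We have shown that the $U$-invariant sets, the $N$-invariant sets and the Pinsker $\sigma$-algebra agree modulo $\mu$. So $\mu$ is $U$-ergodic exactly when it has the $K$-property.

\subsection{Proof of Theorem \ref{main} for $\lambda$}

Let $E$ be a $U$-invariant Borel set. Since $U$ is normal in $N$, the set
\[
E_x=\{\pi z:\ xz\in E\}\subset V
\]
depends only on $xU$. Moreover $E_{xz}=E_x-\pi z$.

For $\psi\in C_c(V)$, the function $x\mapsto\int_{E_x}\psi$ is Borel and $U$-invariant. By the previous subsection, it agrees $\mu$-almost everywhere with an $N$-invariant function. Let $\psi$ run through a countable dense family. We find that for almost every $x$, and $\sigma_x$-almost every $z$, translation by $\pi z$ preserves $E_x$ up to a Lebesgue null set. Hence $E_x$ is essentially invariant under the closed subgroup $V_x$ generated by $\pi(\supp\sigma_x)$.

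We have $V_{Tx}=bV_x$. So $T$ multiplies by $b$ the distance from the identity component of $V_x$ to its other components. By Poincar\'e recurrence there are no other components, and $V_x$ is a vector subspace. By non-degeneracy, $V_x=V$.

Thus $E_x$ is null or conull for $\mu$-almost every $x$. The Borel set $E'=\{x:E_x\text{ is conull}\}$ is $N$-invariant, and $\lambda(E\triangle E')=0$. Finally, $\lambda$ and $\mu$ agree on $N$-invariant sets. So $\lambda$ is $U$-ergodic if and only if $\mu$ is. \qed

\subsection{Proof of Corollary \ref{BR}}

Let $\mu$ be the normalised Bowen--Margulis--Sullivan measure on $X$. It is ergodic \cite{Wi} and has entropy $\delta$ \cite{OP}. The support of $\sigma_x$ is the limit set, read in the chart given by $x$. This set is Zariski-dense because $\Gamma$ is, so $\mu$ is non-degenerate.

The measure $\lambda$ is equivalent to the Burger--Roblin measure, which is $N$-ergodic \cite{Wi}. If $\delta>\codim U$, Theorem \ref{main}(1) shows that both measures are $U$-ergodic. Otherwise, take a conull set as in Theorem \ref{main}(2), and inside it a compact set of measure strictly between $0$ and $1$. Its $U$-saturation has the same measure, so $\mu$ is not $U$-ergodic. \qed

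\section{Dimension of limit sets}\label{limitsets}

Here $\dim$ is Hausdorff dimension for the spherical metric. In the charts $z\mapsto gzP^-$, this metric is locally equivalent to the Euclidean metric of $N$.

\subsection{The upper bound}

The set $\Lambda_c$ has dimension $\delta$ for the distance $d$ \cite{Pa}. In a bounded region, a $d$-ball of radius $\rho$ lies in a Euclidean ball of radius $O(\rho)$. It is also covered by $O(\rho^{-p})$ Euclidean balls of radius $\rho^2$. As in \cite{BTW}, these two coverings give $\dim\Lambda_c\le\delta$ and $\dim\Lambda_c\le(\delta+p)/2$.

\subsection{A lower bound from each invariant measure}

The next estimate is a form of Dufloux's inequality \cite{Du1}, combined with Theorem \ref{formula}.

\begin{lem}\label{lower}
If $X$ carries a non-degenerate ergodic measure of entropy $h$, then $\dim\Lambda_c\ge\min(h,(h+p)/2)$.
\end{lem}

\begin{proof}
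Let $\eps>0$, and let $\X_n$ be given by Lemma \ref{strips} for $U=Z$ and $s=h_Z+\eps$. There are $n_0$ and a set $X'$ of positive measure such that every $x\in X'$ has a conical past endpoint and satisfies
\[
T^nx\in\X_n,\qquad\sigma_x(B_{2b^{-2n}})\le b^{-2(h-\eps)n}\sigma_x(B_1)\qquad\text{for all }n\ge n_0.
\]
Choose a plaque on which $X'$ has positive conditional measure, and let $\sigma$ be the restriction of that conditional measure to $X'$.

A Euclidean ball of radius $b^{-2n}$ has $d$-diameter $O(b^{-n})$. Its projection to $N/Z$ has diameter $O(b^{-2n})$. Apply Lemma \ref{strips} after dilating by $\alpha^n$. The points of $X'$ in this ball are covered by $O(b^{(h_Z+\eps)n})$ balls of radius $b^{-2n}$ for $d$. So the Euclidean ball has $\sigma$-measure
\[
O\big(b^{(h_Z+\eps)n-2(h-\eps)n}\big).
\]
By the mass distribution principle, $\dim\Lambda_c\ge h-h_Z/2-2\eps$. Finally, $h_Z=\max(0,h-p)$ by Theorem \ref{formula}.
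\end{proof}

\subsection{Proof of Theorem \ref{limit}}

It remains to find non-degenerate measures with entropy close to $\delta$. When the Bowen--Margulis--Sullivan measure is finite, we can use it. In general we use three known results on the geodesic flow of $\Gamma\backslash\H$.
\begin{itemize}
\item The supremum of the entropies of invariant probability measures is $\delta$ \cite{OP}.
\item A compactly supported H\"older potential has pressure at infinity at most $\delta$. If its pressure is larger than $\delta$, it therefore has an equilibrium probability measure \cite{GST}.
\item Such an equilibrium measure is the ergodic Gibbs measure of the potential. The supports of its stable conditionals are given by the whole limit set \cite{PPS}.
\end{itemize}

Let $\eps>0$, and take an invariant probability measure of entropy greater than $\delta-\eps$. Choose a compactly supported H\"older function $\varphi$, with $0\le\varphi\le2\eps$, whose integral for this measure exceeds $\eps$. The pressure of $\varphi$ is larger than $\delta$. So $\varphi$ has an equilibrium measure, of entropy greater than $\delta-2\eps$.

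Lift this measure to an $M$-invariant measure on $X$. Almost every ergodic component of the lift has the same entropy, and the same leafwise measures along $N$ \cite{EL1}. Since the limit set is Zariski-dense, such a component is non-degenerate. Apply Lemma \ref{lower} and let $\eps\to0$. \qed

\end{document}
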